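\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}

\title{Infinitely many contractible periodic orbits\\ on almost every energy level}
\author{Claude}
\date{Autonomous unpublished manuscript}
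\maketitle

\begin{abstract}
We prove a multiplicity theorem for arbitrary proper Hamiltonians on the
cotangent bundle of a closed manifold whose universal cover has
infinite-dimensional real homology: almost every energy level that
surrounds the zero section carries infinitely many geometrically
distinct contractible periodic orbits. No convexity, contact or
non-degeneracy condition is imposed, and nothing is assumed about the
fundamental group. The orbits have bounded mean index and unbounded
action. They come from an instability theorem for the length filtration
of the free loop space of the universal cover.
\end{abstract}

\section{Introduction}

We study in this paper the number of periodic orbits of an autonomous
Hamiltonian system at a fixed energy. The phase space is the cotangent
bundle of a closed connected manifold $Q$, and the Hamiltonian
$H\colon T^*Q\to\R$ is any smooth function that is proper and bounded
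below. Our one hypothesis is that the real homology of the universal
cover of $Q$ has infinite dimension. We show that, for almost every $E$
larger than the maximum of $H$ on the zero section, the level $\{H=E\}$
carries infinitely many geometrically distinct periodic orbits that are
contractible in $T^*Q$. This is Theorem~\ref{thm:main}. The same
conclusion follows for every hypersurface of contact type that surrounds
the zero section, and in particular for every Reeb flow on the cosphere
bundle (Corollary~\ref{cor:reeb}).

The proof rests on a property of the free loop space of the universal
cover. In every sufficiently long interval of degrees, either the
homology of that space is not carried by loops of bounded length, or the
relations between its classes are not. We establish this by playing two
facts against each other. Arbitrarily many cocycles on the cover
transgress to algebraically independent classes on the loop space. But a
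loop of bounded length meets only boundedly many simplices, so that most
linear combinations of these cocycles vanish along it. Here is a simple
case of the theorem.

\medskip
{\bf Example}\quad Let $Q=Q_1\# Q_2$ have dimension at least $3$, where
$\pi_1(Q_1)$ is infinite and $Q_2$ is any closed connected manifold other
than a simply connected rational homology sphere. One may take
$T^4\#\CP^2$, for instance. For any $H$ as above, almost every high level
carries infinitely many geometrically distinct contractible periodic
orbits. The hypothesis on the cover is checked after
Corollary~\ref{cor:reeb}.

\medskip
The result joins two lines of work. The first begins with Gromoll and
Meyer \cite{GM} and Vigu\'e-Poirrier and Sullivan \cite{VS}: a simply
connected closed Riemannian manifold whose rational cohomology needs at
least two generators has infinitely many closed geodesics. McLean
\cite{McL} and Hryniewicz and Macarini \cite{HM} extended this to Reeb
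flows on cosphere bundles. For Riemannian metrics the condition on the
cohomology has very recently been removed; see \cite{CDZ,Fin} and the
work of OpenAI on spheres cited there. The Gromoll--Meyer method needs
unbounded Betti numbers for the loop space of $Q$ itself, and when
$\pi_1(Q)$ is infinite these are not controlled by the universal cover.
The published results that I know in that case use special properties of
the group, such as being infinite cyclic (Bangert and Hingston
\cite{BH}), having an unsolvable word problem (Nabutovsky \cite{N}), or
having suitable subgroups of finite index (Paternain and Petean
\cite{PP}).

The second line concerns levels of general Hamiltonians. It goes back to
Hofer and Viterbo \cite{HV}, Struwe \cite{St} and Hofer and Zehnder
\cite{HZ}. In cotangent bundles, Weber \cite{W} found orbits in prescribed
non-trivial homotopy classes. Albers, Frauenfelder and Oancea \cite{AFO}
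found one contractible orbit on almost every level when the Hurewicz map
$\pi_2(Q)\to H_2(Q)$ is non-zero. Infinitely many orbits on almost every
low level are known for some convex systems, notably magnetic flows on
surfaces \cite{AMMP}. I know of no published theorem that gives
infinitely many contractible orbits on a level without a convexity or
contact hypothesis.

The algebra in Section~\ref{se:loops} adapts an idea from group theory:
Kropholler's theorem on groups of type $FP_\infty$ \cite{Kr}, as applied
to wreath products by Fournier-Facio, Kropholler, Lyman and Zaremsky
\cite{FKLZ}, plays a finiteness condition against an abelian subgroup of
infinite rank. We do not use their results.

A short last section explains why the method stops at covers with
finite-dimensional homology, and states what I expect in that case.

\section{An instability theorem for loop spaces}\label{se:loops}

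\subsection{Stable degrees and transgressed forms}

Let $Q$ be a closed connected Riemannian manifold of dimension $n$ and
let $X$ be its universal cover. Homology and cohomology have real
coefficients. Throughout Sections~\ref{se:loops} and~\ref{se:orbits} we
assume that $H_*(X)$ has infinite dimension. Let $k$ be the smallest
degree with $\dim H_k(X)=\infty$, and put
$$r=k-1\ge1.$$
Denote by $\La$ the Hilbert manifold of $W^{1,2}$ loops
$\ga\colon\R/\Z\to X$, by $\ev\colon\La\to X$ the map
$\ga\mapsto\ga(0)$, and by $\La^L$ the open set where
$\int|\dot\ga|^2<L^2$. A loop in $\La^L$ has length less than $L$.

\begin{definition}
A degree $j$ is {\em stable} if the following two conditions hold:
\begin{enumerate}
\item[(S1)] for some $L$, the map $H_j(\La^L)\to H_j(\La)$ is onto;
\item[(S2)] for every $L$ there is $L'>L$ such that every class of
$H_j(\La^L)$ that vanishes in $H_j(\La)$ already vanishes in
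$H_j(\La^{L'})$.
\end{enumerate}
Otherwise $j$ is {\em unstable}.
\end{definition}

These conditions are modelled on Brown's finiteness criterion \cite{Br}.
We use them in the following form.

\begin{lemma}\label{le:relative}
Suppose that $j$ and $j+1$ are stable. For every $L$ and all large enough
$L'$, the restriction
$H^{j+1}(\La,\La^{L'})\to H^{j+1}(\La,\La^L)$ is zero.
\end{lemma}

\begin{proof}
Take $L'$ large enough for (S2) in degree $j$ and for (S1) in degree
$j+1$. The boundary of a class $y\in H_{j+1}(\La,\La^L)$ vanishes in
$H_j(\La)$, hence in $H_j(\La^{L'})$. So the image of $y$ in
$H_{j+1}(\La,\La^{L'})$ comes from $H_{j+1}(\La)$, and it is zero by
(S1). Now dualise.
\end{proof}

Lift a smooth triangulation of $Q$ to $X$. Let $C^*$ be the complex of
all real simplicial cochains on $X$, with coboundary $\delta$, and let
$\St(\si)$ be the open star of a simplex $\si$. Choose a smooth partition
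of unity $\{\chi_x\}$ subordinate to the open stars of the vertices. The
Whitney form of $\si=[x_0,\ldots,x_i]$ is
$$W_\si=i!\sum_{a=0}^i(-1)^a\chi_{x_a}\,d\chi_{x_0}\wedge\cdots\wedge
\widehat{d\chi_{x_a}}\wedge\cdots\wedge d\chi_{x_i}.$$
It is supported in $\St(\si)$. The map $W(u)=\sum_\si u(\si)W_\si$
satisfies $dW=W\delta$ and $W(1)=1$, and it induces the de Rham
isomorphism \cite{Wh}.

Write $\Ee(Y)$ for the de Rham algebra of a separable Hilbert manifold
$Y$. It computes $H^*(Y)$. The transgression of a closed $k$--form
$\alpha$ on $X$ is the closed $r$--form on $\La$ given by
$$\operatorname{tr}(\alpha)_\ga(\xi_1,\ldots,\xi_r)=
\int_0^1\alpha\big(\dot\ga(t),\xi_1(t),\ldots,\xi_r(t)\big)\,dt;$$
see Chen \cite{Ch}. It vanishes at $\ga$ if $\alpha$ vanishes along $\ga$.

Given a finite-dimensional space $V$ of simplicial $k$--cocycles, let
$S=\bigoplus_l S^l$ be the free graded commutative algebra on $V$, where
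$V$ is placed in degree $r$ and $l$ is the word length. Thus $S$ is a
polynomial algebra for even $r$ and an exterior algebra for odd $r$. Give
it the zero differential. Then $v\mapsto\operatorname{tr}W(v)$ extends to
a map of differential graded algebras $S\to\Ee(\La)$.

\begin{lemma}\label{le:test}
For every $m$ there are an $m$--dimensional space $V$ of $k$--cocycles, a
Hilbert manifold $Y$ and a smooth map $e\colon Y\to\La$ such that the
composition $S\to\Ee(\La)\to\Ee(Y)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
By the Hurewicz theorem modulo the class of abelian groups of finite rank
\cite{Se}, the image of $\pi_k(X)$ spans a subspace of finite codimension
in $H_k(X)$. Choose smooth based maps $z_1,\ldots,z_m\colon S^k\to X$
with linearly independent homology classes, and cocycles
$v_1,\ldots,v_m$ with $\langle v_a,z_b\rangle=\delta_{ab}$. Let $V$ be
their span.

If $k$ is odd, let $Y_0$ be the based loop space $\Omega S^k$. If $k$ is
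even, let $Y_0=S^r$, mapped smoothly to $\Omega S^k$ by a generator of
$\pi_r$. In both cases $H^*(Y_0)$ is the free graded commutative algebra
on one class $y$ of degree $r$, the transgression of a $k$--form of
integral $1$ on $S^k$. Put $Y=Y_0^m$, and let $e(\ga_1,\ldots,\ga_m)$ be
the concatenation of the loops $z_a\circ\ga_a$. Transgression is additive
under concatenation. Hence $e^*\operatorname{tr}W(v_a)$ represents the
class $y$ on the $a$th factor, and the K\"unneth formula gives the claim.
\end{proof}

\subsection{The module attached to a length}\label{ss:module}

By a {\em module} we mean a differential graded left $S$--module. A
{\em morphism of degree $c$} raises degrees by $c$ and commutes, without
signs, with the differentials and with the action of $S$. Homotopies
satisfy $h(fx)=(-1)^{|f|}fh(x)$ for $f\in S$.

Fix $L>0$ and a space $V$ with basis $v_1,\ldots,v_m$. Call a
$k$--simplex {\em close} to $\si$ if its open star meets the
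$L$--neighbourhood of $\St(\si)$. Since $Q$ is compact, the number of
$k$--simplices close to $\si$ is at most a constant $N(L)$ that does not
depend on $\si$. Set
$$K_\si=\{v\in V: v\text{ vanishes on every $k$--simplex close to }\si\}.$$
If $\si$ is a face of $\si'$, then $K_\si\subset K_{\si'}$. Moreover
\begin{equation}\label{eq:dim}
\dim K_\si\ge m-N(L).
\end{equation}

Let $\bar S=\bigoplus_l\bar S^l$ be the free graded commutative algebra
on a second copy $\bar V$ of $V$, placed in degree $r-1$, and let
$\bar S_\si$ be the subalgebra generated by $\bar K_\si$. The algebra
$S\otimes\bar S$ carries the Koszul differential
$$\kappa=\sum_a v_a\frac{\partial}{\partial\bar v_a}.$$
The tensor product $S\otimes\bar S\otimes C^*$ is a module, with
differential
$$D(f\otimes u)=\kappa f\otimes u+(-1)^{|f|}f\otimes\delta u,
\qquad f\in S\otimes\bar S,\ u\in C^*.$$

\begin{definition}
Let $G^{l,i}\subset\bar S^l\otimes C^i$ be the space of
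$\bar S^l$--valued $i$--cochains whose value on each simplex $\si$ lies
in $\bar S_\si^l$. The {\em module attached to $L$} is
$$\Pp=\bigoplus_{0\le l\le n+1}\ \bigoplus_{0\le i\le n}S\otimes G^{l,i}.$$
We denote by $\one\in G^{0,0}$ the constant cochain with value $1$.
\end{definition}

We have $\kappa G^{l,i}\subset V\otimes G^{l-1,i}$ and
$\delta G^{l,i}\subset G^{l,i+1}$, so $\Pp$ is a submodule, and
$D\one=0$. Both terms of $D$ lower $l-i$ by one. Filtering by $l-i$
therefore gives a chain of submodules
\begin{equation}\label{eq:filtration}
0=\Pp_0\subset\Pp_1\subset\cdots\subset\Pp_{2n+2}=\Pp
\end{equation}
whose successive quotients are free over $S$ with zero differential. The
generators $G^{l,i}$ have degree $l(r-1)+i$, which lies between $0$ and
$(n+1)r-1$. Neither the length of this chain nor this range of degrees
depends on $L$ or $V$.

The next two lemmas say that $\Pp$ maps non-trivially to the forms on
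$\La^L$, but not to $S$.

\begin{lemma}\label{le:theta}
There is a morphism $\theta\colon\Pp\to\Ee(\La^L)$ of degree $0$ with
$\theta(\one)=1$.
\end{lemma}

\begin{proof}
Set $\theta(u)=\ev^*W(u)$ for $u\in G^{0,i}=C^i$, set $\theta=0$ on
$G^{l,i}$ for $l\ge1$, and extend $S$--linearly. Since $dW=W\delta$, it
only remains to check that $\theta(\kappa g)=0$ for $g\in G^{1,i}$. Write
$g(\si)=\bar w_\si$ with $w_\si\in K_\si$. Then
$$\theta(\kappa g)=\sum_\si\operatorname{tr}W(w_\si)\wedge\ev^*W_\si.$$
Let $\ga\in\La^L$. If $\ga(0)\notin\St(\si)$, the second factor vanishes
at $\ga$. If $\ga(0)\in\St(\si)$, then $\ga$ lies in the
$L$--neighbourhood of $\St(\si)$. There $W(w_\si)$ is identically zero,
so the first factor vanishes at $\ga$.
\end{proof}

\begin{lemma}\label{le:koszul}
Let $s\ge0$ and suppose that $\dim K_\si>n+s$ for every $\si$. Then every
morphism $\phi\colon\Pp\to S$ of degree $sr$ satisfies $\phi(\one)=0$.
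\end{lemma}

\begin{proof}
(A)\quad For a simplex $\si$, consider the complex
$$T_\si^l=\operatorname{Hom}(\bar S^l_\si,S^{s+l}),\qquad
(\partial u)(g)=\sum_a v_a\,u\Big(\frac{\partial g}{\partial\bar v_a}\Big),$$
with $T^{-1}_\si=0$. We claim that it is exact at each $l\le n$.

The differential does not depend on the basis of $V$, so we may assume
that $v_1,\ldots,v_c$ is a basis of $K_\si$, where $c>n+s$. Our complex
is the summand of $\bigoplus_l\operatorname{Hom}(\bar S^l_\si,S)$ that
raises word length by $s$. The larger complex is the tensor product of
the free algebra on $v_{c+1},\ldots,v_m$, placed at $l=0$, with $c$
complexes in one variable $v$.

If $r$ is even, each of these is $\R[v]\xrightarrow{\,v\,}\R[v]$, which
has cohomology only at $l=1$. The product has cohomology only at
$l=c>n$.

If $r$ is odd, each of them is
$$\R[v]/v^2\xrightarrow{\,v\,}\R[v]/v^2\xrightarrow{\,2v\,}
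\R[v]/v^2\xrightarrow{\,3v\,}\cdots,$$
whose cohomology is spanned by $v$ at $l=0$. The cohomology of the
product consists of the multiples of $v_1\cdots v_c$ at $l=0$. These have
word length at least $c>s$, so they do not occur in our summand. The
claim follows.

\medskip
(B)\quad For fixed $i$, the same formula makes
$T^l=\operatorname{Hom}(G^{l,i},S^{s+l})$ into a complex. We have
$G^{l,i}=\prod_{\dim\si=i}\bar S^l_\si$, and $S^{s+l}$ has finite
dimension. Hence $T^\bullet$ is the dual of the product of the duals of
the complexes $T_\si^\bullet$. Products and duals of vector spaces
preserve exactness, so $T^\bullet$ is exact at each $l\le n$.

\medskip
(C)\quad The space $G^{i,i}$ has degree $ir$, so $\phi$ restricts to a
map $\phi_i\colon G^{i,i}\to S^{s+i}$. We make
$\phi_n,\phi_{n-1},\ldots,\phi_0$ vanish in turn, without changing
$\phi(\one)$.

Suppose that $\phi_a=0$ for all $a>i$. This holds for $i=n$, because $X$
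has no simplices of higher dimension. If $g\in G^{i+1,i}$, then
$\delta g\in G^{i+1,i+1}$, and therefore
$$0=\phi(Dg)=\phi(\kappa g)=(\partial\phi_i)(g).$$
By (B), $\phi_i=\partial u$ for some $u\colon G^{i-1,i}\to S^{s+i-1}$.
For $i=0$ this means that $\phi_0=0$. Let $h$ be the homotopy that equals
$(-1)^ru$ on $G^{i-1,i}$ and vanishes on all other generators. Then $hD$
equals $\phi_i$ on $G^{i,i}$, and it vanishes on $G^{a,a}$ for $a>i$ and
on the cycle $\one$. Replacing $\phi$ by $\phi-hD$ completes the step. At
the end, $\phi(\one)=\phi_0(\one)=0$.
\end{proof}

\subsection{The instability theorem}

We will need a form of Kelly's ghost lemma \cite{Ke}.

\begin{lemma}\label{le:ghost}
Let $\Mm_{2n+2}\to\cdots\to\Mm_1\to\Mm_0$ be morphisms of degree $0$,
each of which induces zero on $H^j$ for $c\le j\le c+(n+1)r-1$. Then
every morphism $\Pp\to\Mm_{2n+2}$ of degree $c$ becomes null-homotopic in
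$\Mm_0$.
\end{lemma}

\begin{proof}
Use the filtration \eqref{eq:filtration}. The generators of $\Pp_1$ are
cycles, so their images in $\Mm_{2n+1}$ are boundaries. Thus the
composition $\Pp\to\Mm_{2n+1}$ is null-homotopic on $\Pp_1$. Extending
the homotopy by zero on the other generators, we see that this
composition is homotopic to a morphism that factors through $\Pp/\Pp_1$.
Repeat the argument with $\Pp/\Pp_1$, and so on.
\end{proof}

We can now prove the result for which this section was set up.

\begin{theorem}\label{thm:unstable}
For every integer $s\ge0$ there is an unstable degree $j$ with
$$sr\le j\le(s+n+1)r.$$
\end{theorem}

\begin{proof}
Suppose that all these degrees are stable. We choose the lengths first
and the cocycles afterwards.

By (S1) there is $L_0$ such that $H^{sr}(\La)\to H^{sr}(\La^{L_0})$ is
injective. By Lemma~\ref{le:relative} there are
$L_0<L_1<\cdots<L_{2n+2}=L$ such that all the restrictions
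\begin{equation}\label{eq:ghosts}
H^{j+1}(\La,\La^{L_a})\longrightarrow H^{j+1}(\La,\La^{L_{a-1}}),
\qquad sr\le j\le(s+n+1)r-1,
\end{equation}
are zero. Now take $m=N(L)+n+s+1$, take $V$ and $e\colon Y\to\La$ from
Lemma~\ref{le:test}, and let $\Pp$ be the module attached to $L$. The
element $\beta=v_1\cdots v_s$ of $S$ is non-zero and has degree $sr$.
Composing the morphism of Lemma~\ref{le:theta} with right multiplication
by the image of $\beta$, we obtain a morphism
$$\theta_\beta\colon\Pp\longrightarrow\Ee(\La^L)$$
of degree $sr$ that sends $\one$ to the image of $\beta$.

Let $\Mm_a$ be the mapping cone of $\Ee(\La)\to\Ee(\La^{L_a})$, so that
$H^j(\Mm_a)=H^{j+1}(\La,\La^{L_a})$. By \eqref{eq:ghosts} and
Lemma~\ref{le:ghost}, the composition
$$\Pp\xrightarrow{\ \theta_\beta\ }\Ee(\La^L)\longrightarrow
\Ee(\La^{L_0})\longrightarrow\Mm_0$$
is null-homotopic. Hence there is a morphism $\psi\colon\Pp\to\Ee(\La)$
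of degree $sr$ whose restriction to $\La^{L_0}$ is homotopic to that of
$\theta_\beta$. By the choice of $L_0$, the form $\psi(\one)$ is
cohomologous to the image of $\beta$ on the whole of $\La$.

The cone of $S\to\Ee(Y)$ is acyclic. Lemma~\ref{le:ghost}, applied to its
identity map, shows that every morphism from $\Pp$ to this cone is
null-homotopic. Therefore $e^*\psi\colon\Pp\to\Ee(Y)$ lifts, up to
homotopy, to a morphism $\phi\colon\Pp\to S$ of degree $sr$. Since
$S\to H^*(Y)$ is an isomorphism, $\phi(\one)=\beta\ne0$. In view of
\eqref{eq:dim}, this contradicts Lemma~\ref{le:koszul}.
\end{proof}

{\bf Remark}\quad The deck group was used only to obtain the bound
$N(L)$. In particular the cocycles need not be invariant under any
subgroup, which is why no hypothesis on $\pi_1(Q)$ appears.

\section{How instability produces periodic orbits}\label{se:orbits}

Let $\la=p\,dq$ be the Liouville form of $T^*Q$, and define Hamiltonian
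vector fields by $\iota_{X_H}d\la=-dH$. A periodic orbit is always taken
with a choice of period, which need not be minimal. It is {\em
contractible} if it is so as a loop in $T^*Q$. Two orbits are {\em
geometrically distinct} if their images differ.

Since $c_1(T^*Q)$ vanishes on spheres, a contractible periodic orbit $x$
has a well-defined mean index $\hat\mu(x)\in\R$; see Salamon and Zehnder
\cite{SZ}. We choose the sign for which the Conley--Zehnder index $\mu$
agrees with the Morse index in the convex case. The mean index depends
continuously on the linearised flow, it is multiplied by $l$ when the
orbit is iterated $l$ times, and $|\mu(x)-\hat\mu(x)|\le n$ when $x$ is
non-degenerate. It does not change when $H$ is replaced by $f\circ H$
with $f'>0$ on the level of $x$. Indeed, after rescaling time, the two
linearised flows differ by a shear $1+t\,c\,X_H\otimes dH$, and letting
$c$ go to $0$ does not change the eigenvalues of the return map.

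We will prove:

\begin{theorem}\label{thm:main}
Let $Q$ be a closed connected $n$--manifold whose universal cover $X$ has
infinite-dimensional real homology, and let $r+1$ be the smallest degree
in which this happens. Let $H\colon T^*Q\to\R$ be smooth, proper and
bounded below, and let $E_0$ be its maximum on the zero section. Then for
almost every $E>E_0$ and every integer $s\ge0$, the level $\{H=E\}$
carries a sequence of contractible periodic orbits $x_i$ with
$$\int_{x_i}\la\longrightarrow\infty,\qquad
sr-n-1\ \le\ \hat\mu(x_i)\ \le\ (s+n+1)r+n+1.$$
In particular, almost every level above $E_0$ carries infinitely many
geometrically distinct contractible periodic orbits.
\end{theorem}

Some restriction on the energy is needed, since the levels near a minimum
of $H$ may be irrational ellipsoids.

\begin{cor}\label{cor:reeb}
Let $Q$ be as in Theorem~\ref{thm:main}, and let $\Sigma\subset T^*Q$ be
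a closed connected hypersurface of contact type that bounds a compact
neighbourhood of the zero section. Then $\Sigma$ carries infinitely many
geometrically distinct contractible closed characteristics. This applies
to the Reeb flow of every contact form for the standard contact structure
on the cosphere bundle of $Q$, and hence to every Finsler geodesic flow.
\end{cor}

\begin{proof}
Flowing $\Sigma$ along a transverse Liouville field gives a family of
hypersurfaces that fill a neighbourhood of $\Sigma$, and the flow
identifies their characteristic foliations. Choose $H$ so that these
hypersurfaces are exactly its levels near $1$, with $H<1$ inside
$\Sigma$. Then $E_0<1$, and the theorem applies to one of these levels.
Finally, up to sign, the contact forms on the cosphere bundle are the
restrictions of $\la$ to the fibrewise starshaped hypersurfaces.
\end{proof}

Let us check the example of the introduction. If $Q_2$ is simply
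connected, then $H_i(Q_2)\ne0$ for some $0<i<n$. The cover $X$ has
infinitely many connected summands $Q_2$, so $\dim H_i(X)=\infty$. If
$Q_2$ is not simply connected, then $\pi_1(Q_1)*\pi_1(Q_2)$ has
infinitely many ends, so $H_{n-1}(X)\cong H^1_c(X)$ has infinite
dimension.

The proof of Theorem~\ref{thm:main} has two steps. We first use Floer
homology to find an orbit with large action and prescribed mean index on
some level in a given interval. We then bound the periods, so as to find
such an orbit on almost every level.

\subsection{Floer homology on the universal cover}

Call $F\colon T^*Q\to\R$ {\em admissible} if, outside a compact set, it
equals $\tau|p|$ plus a constant, where $\tau>0$ is not the length of a
closed geodesic. The lengths of closed geodesics form a closed set of
measure zero. So do the actions $\int_x\la-\int_0^1F(x)\,dt$ of the
contractible $1$--periodic orbits of $F$, which form its {\em spectrum}.

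Suppose that $-1$ and $T\in(0,\infty]$ are not in the spectrum. We write
$HF^T_*(F)$ for the Floer homology of the contractible orbits in the
action window $(-1,T)$, with coefficients in the local system
$\R[\pi_1Q]$. Concretely, take a small non-degenerate perturbation of $F$
on $T^*Q$. The chains are finite real combinations of lifts to $T^*X$ of
its contractible orbits, and the differential counts the lifts of its
Floer cylinders. All the analysis thus takes place on $T^*Q$. We use the
orientations twisted by $w_2(Q)$, as in the corrigendum to \cite{AS} and
in \cite{Ab}. We need three standard properties.

\begin{enumerate}
\item[(F1)] There are natural maps $HF^T_*(F)\to HF^{T'}_*(F)$ for
$T\le T'$, and continuation maps $HF^T_*(F)\to HF^T_*(F')$ for $F\le F'$.
They are functorial and commute with each other.

\item[(F2)] If every contractible $1$--periodic orbit $x$ of action
greater than $T$ satisfies $|\hat\mu(x)-j|>n+1$, then
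$HF^T_j(F)\to HF^\infty_j(F)$ is an isomorphism.

\item[(F3)] Let $G=h(|p|)$ be admissible with slope $\tau$, where $h$ is
convex and vanishes near $0$. For $0\le\ell\le\tau$ put
$h^*(\ell)=\max_{\rho\ge0}(\rho\ell-h(\rho))$, and let $\ell_G(T)$ be the
largest $\ell\le\tau$ with $h^*(\ell)\le T$. Then
$$HF^T_*(G)\cong H_*(\La^{\ell_G(T)}).$$
For such Hamiltonians, the maps in (F1) correspond to the maps induced by
inclusion.
\end{enumerate}

Property (F2) follows from the exact sequence of action windows. The
orbits of action greater than $T$ form a compact set, so a small
perturbation has no generator of action greater than $T$ in degree $j$ or
$j+1$.

Property (F3) is the filtered form of Viterbo's theorem \cite{V}. See
Weber \cite{W} for convex radial Hamiltonians, Abbondandolo and Schwarz
\cite{AS} for the chain isomorphism, and \cite{Ab,CHO} for local
coefficients. The chain maps and homotopies in these proofs count paths
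of loops in $Q$, so they lift to $X$. Since $\La$ is the regular
$\pi_1Q$--covering of the space of contractible loops in $Q$, homology
with coefficients in $\R[\pi_1Q]$ is the ordinary homology of $\La$ and
of its subsets $\La^\ell$.

We will use (F3) through two estimates. If $h$ vanishes on $[0,\rho_0]$
and is affine on $[\rho_1,\infty)$, then
$\rho_0\ell\le h^*(\ell)\le\rho_1\ell$, and so
\begin{equation}\label{eq:ell}
\min(\tau,T/\rho_1)\ \le\ \ell_G(T)\ \le\ T/\rho_0.
\end{equation}

Now let $H$ be as in Theorem~\ref{thm:main}, and fix $E_0<a<b$.

\begin{definition}
Given a degree $j$ and a number $B>0$, a {\em $(j,B)$--orbit} is a
contractible periodic orbit $x$ with $\int_x\la\ge B$ and
$|\hat\mu(x)-j|\le n+1$.
\end{definition}

\begin{prop}\label{prop:key}
Let $j$ be unstable and let $B>0$. There is $A>0$ with the following
property. If $f\colon\R\to\R$ is smooth and non-decreasing, with $f=0$ on
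$(-\infty,a]$ and $f=A$ on $[b,\infty)$, then $f\circ H$ has a
$(j,B)$--orbit of period $1$.
\end{prop}

\begin{proof}
Choose $0<2\eps<R$ so that $H<a$ where $|p|\le2\eps$, and $H>b$ where
$|p|\ge R$.

\medskip
(A)\quad We first choose a level $T_0$, a slope $\tau$ and a class $y$.
There are two cases. In both we write $L_1=(T_0+1)/\eps$, and we take
$\tau>L_1$ outside the set of lengths of closed geodesics.

If (S1) fails, let $T_0=B$. Some class of $H_j(\La)$ does not come from
$\La^{L_1}$. Take $\tau$ so large that it is the image of a class
$y\in H_j(\La^\tau)$.

Otherwise (S2) fails for some $L$. Let $T_0=\max(B,(R+1)L)$, so that
$L_1>L$. There is a class $y\in H_j(\La^L)$ that vanishes in $\La$ but
not in $\La^{L_1}$. Take $\tau$ so large that $y$ vanishes in
$\La^\tau$.

Let $\tau_0<\tau$ be the largest length of a closed geodesic below
$\tau$, or $0$ if there is none. Choose $A>1$ so large that
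\begin{equation}\label{eq:A}
(R+1+A/\tau)\,\tau_0-A<-1.
\end{equation}

(B)\quad Let $f$ be as in the statement. Take a smooth convex function
$h_-\colon\R\to\R$ that vanishes on $(-\infty,R]$ and has slope $\tau$ on
$[R+1,\infty)$. Put
$$G_-=h_-(|p|),\qquad F=f\circ H+h_-(|p|-A/\tau).$$
Then $G_-\le F$. This is clear where $|p|\le R$. Elsewhere $f\circ H=A$,
and $h_-(\rho)-h_-(\rho-A/\tau)\le A$. Since $F=0$ where $|p|\le2\eps$,
there is also an admissible $G_+=h_+(|p|)\ge F$, with $h_+$ convex and
zero on $[0,\eps]$.

Choose $T\in(T_0,T_0+1)$ outside the spectra of $G_-$, $F$ and $G_+$. If
$-1$ is in the spectrum of $F$, move the lower end of all our windows
slightly. This has no effect on $G_\pm$, whose actions are non-negative.
By (F1) we have a commutative diagram
$$\begin{array}{ccccc}
HF^T_j(G_-)&\longrightarrow&HF^T_j(F)&\longrightarrow&HF^T_j(G_+)\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
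HF^\infty_j(G_-)&\longrightarrow&HF^\infty_j(F)&\longrightarrow&
HF^\infty_j(G_+).
\end{array}$$
By (F3), its lower left corner is $H_j(\La^\tau)$. By \eqref{eq:ell}, its
upper right corner is $H_j(\La^\ell)$ for some $\ell\le L_1$.

\medskip
(C)\quad We claim that the middle vertical arrow is not an isomorphism.

In the first case, regard $y$ as an element of the lower left corner. If
the middle arrow were onto, the image of $y$ in the lower right corner
would come from the upper right corner. Then the image of $y$ in
$H_j(\La)$ would come from $\La^{L_1}$, contrary to its choice.

In the second case, \eqref{eq:ell} gives $\ell_{G_-}(T)\ge L$, so $y$
defines an element of the upper left corner. It vanishes in the lower
left corner. If the middle arrow were injective, $y$ would vanish in
$HF^T_j(F)$, hence in the upper right corner, and hence in
$H_j(\La^{L_1})$. This again contradicts its choice.

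\medskip
(D)\quad By (F2), $F$ has a contractible $1$--periodic orbit $x$ with
action greater than $T$ and $|\hat\mu(x)-j|\le n+1$. We show that $x$
does not lie in the invariant region $|p|\ge R$. A constant orbit there
has action $-A$. A non-constant one projects to a closed geodesic of
length at most $\tau_0$, at a radius at most $R+1+A/\tau$, and $F\ge A$
along it. Its action is negative by \eqref{eq:A}. So $x$ lies where
$|p|<R$, and it is an orbit of $f\circ H$. Since $F\ge0$, we have
$\int_x\la>T>B$.
\end{proof}

\subsection{End of the proof}

The passage to almost every level is a version of the argument of Struwe
\cite{St} and Hofer and Zehnder \cite{HZ}; compare Macarini and Schlenk
\cite{MS}. For $E\in[a,b]$, let $\Pi(E)\in[0,\infty]$ be the infimum of
the periods of the $(j,B)$--orbits of $H$ on the level $\{H=E\}$. It is
$\infty$ if there is no such orbit.

\begin{prop}\label{prop:periods}
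If $j$ is unstable, then $\Pi$ is lower semicontinuous and
$$\int_a^b\Pi(E)\,dE\le A,$$
where $A$ is the constant of Proposition~\ref{prop:key}.
\end{prop}

\begin{proof}
The function $\la(X_H)$ is bounded on the compact set $H^{-1}([a,b])$, so
the periods of $(j,B)$--orbits there have a positive lower bound. By the
Arzel\`a--Ascoli theorem, a sequence of such orbits with bounded periods
has a subsequence that converges to a periodic orbit. The limit is a
$(j,B)$--orbit, because the three defining conditions are closed. Thus
$\Pi$ is positive and lower semicontinuous.

Suppose that its integral exceeds $A$. Approximating $\Pi$ from below, we
find a smooth function $g$, compactly supported in $(a,b)$, with
$0\le g<\Pi$ and $\int g=A$. Apply Proposition~\ref{prop:key} to
$f(E)=\int_{-\infty}^Eg$. The orbit it provides is non-constant, so it
lies on a level $E\in(a,b)$ with $g(E)>0$. After reparametrisation it is
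a $(j,B)$--orbit of $H$ of period $g(E)<\Pi(E)$. This contradicts the
definition of $\Pi$.
\end{proof}

{\bf End of the proof of Theorem~\ref{thm:main}}\quad
For each $s\ge0$, Theorem~\ref{thm:unstable} gives an unstable degree
$j_s\in[sr,(s+n+1)r]$. By Proposition~\ref{prop:periods}, almost every
level in $[a,b]$ carries a $(j_s,B)$--orbit. Let $s$ and $B$ run through
the non-negative and positive integers respectively, and let $[a,b]$ run
through countably many intervals that cover $(E_0,\infty)$. We conclude
that almost every level above $E_0$ carries a $(j_s,B)$--orbit for all
$s$ and all $B$. This is the first assertion.

For the second, choose $s$ with $sr>n+1$. The mean indices of the orbits
$x_i$ then lie in a compact interval $I\subset(0,\infty)$. The
contractible orbits with a given image are the iterates of the shortest
one among them, and the mean index is homogeneous under iteration. So
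only finitely many of them have mean index in $I$. Since
$\int_{x_i}\la\to\infty$, the $x_i$ have infinitely many different
images. \qed

\section{Covers with finite-dimensional homology}

We close with the case that this paper leaves open. Some hypothesis on
the cover is necessary. A metric of non-positive curvature has no
non-constant contractible closed geodesic, and Katok's Finsler metrics on
spheres have only finitely many closed geodesics \cite{Ka}. In the first
case the cover is contractible, and in the second it is compact.

Between these extremes lie manifolds such as $Q=S^l\times N$, where
$l\ge2$ and $N$ is closed, of positive dimension and non-positively
curved. Our method says nothing about them. For the product of the round
metric with that of $N$, contracting the universal cover of $N$ along
geodesics does not increase the energy of a loop. So $\La^L$ retracts
onto the corresponding space for $S^l$. The Morse indices of the iterated
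great circles tend to infinity, and hence every degree is stable. I
nevertheless expect the conclusion of Corollary~\ref{cor:reeb} to
persist.

\begin{conj}
If the universal cover of a closed manifold $Q$ is neither compact nor
contractible, then every Reeb flow on the cosphere bundle of $Q$ has
infinitely many geometrically distinct contractible periodic orbits.
\end{conj}

Corollary~\ref{cor:reeb} reduces this to the case where the real homology
of the cover has finite dimension.

\end{document}
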